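\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fr}{Fr}

\title{Inductive Counting of Number Fields with Non-concentrated Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong form of Malle's conjecture over $\Q$ for an infinite family of groups that are generated by their elements of minimal index. These groups are not nilpotent and have unbounded derived length, and the leading constant is the expected Euler product. The proof is an induction along abelian normal subgroups that operates at the critical exponent, where every fiber has density zero. The induction starts from the count of cubic fields.
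\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group of even order, and write $\mathcal{F}(G;X)$ for the set of Galois extensions $M/\Q$ inside $\overline{\Q}$ with $\Gal(M/\Q)\cong G$ and $|\disc M|\le X$. In the regular representation, the elements of minimal index in $G$ are its involutions. If they form $b(G)$ conjugacy classes, then Malle's prediction \cite{Malle} reads as follows.

\begin{conjecture}[Malle]\label{conj:malle}
There is a constant $c>0$ such that
\[
\#\mathcal{F}(G;X)\sim cX^{2/|G|}(\log X)^{b(G)-1}.
\]
\end{conjecture}

Alberts, Lemke Oliver, Wang and Wood \cite{ALOWW} call a permutation group \emph{concentrated} if its elements of minimal index generate a proper subgroup. They obtain asymptotics for many concentrated groups by counting the lifts of each $G/T$-extension, for a normal subgroup $T$, and adding the results. Their sum over $G/T$-extensions has to converge, and so a single fiber holds a positive proportion of all the fields. For this reason the method gives no asymptotic for any non-concentrated group.

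Here we give an inductive step for which the sum over fibers diverges. It takes non-concentrated groups to non-concentrated groups, and it can be repeated indefinitely.

\subsection{Example Corollaries}

Choose integers $r_0\ge 3$ and $r_1,r_2,\ldots\ge 1$, and define
\begin{equation}\label{eq:tower}
N_0=C_2,\qquad N_{i+1}=\F_2[N_i]^{r_i}\rtimes N_i,\qquad G_i=C_3\rtimes N_i,
\end{equation}
where $N_i$ acts on $C_3$ by inversion through its quotient $N_0$. Thus $G_0=S_3$. Each $G_i$ is generated by involutions and is not nilpotent. Every finite $2$-group embeds in $G_i$ once $i$ is large.

\begin{corollary}\label{cor:count}
Conjecture \ref{conj:malle} holds for every group $G=G_i$ in \eqref{eq:tower}. More precisely, with $b=b(G)$ there is an $\epsilon>0$ for which
\[
\#\mathcal{F}(G;X)=cX^{2/|G|}(\log X)^{b-1}\bigl(1+O((\log X)^{-\epsilon})\bigr),
\]
where, in terms of the local masses defined in \eqref{eq:mass},
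\[
c=\frac{|G|}{|G^{\rm ab}|\,|\Aut G|}\cdot\frac{(2/|G|)^{b-1}}{(b-1)!}\cdot\mu_\infty(1)\prod_p\Bigl(1-\frac1p\Bigr)^{b}\mu_p(1)>0 .
\]
\end{corollary}

The smallest new example has order $384$, and its counting function is asymptotic to $cX^{1/192}(\log X)^{35}$. The constant is a single Euler product, of the kind predicted by Bhargava \cite{Bhargava} and Loughran--Santens \cite{LS}. The constants in \cite{ALOWW} are infinite sums of Euler products, because there some fixed subfield occurs with positive probability. That does not happen for our groups.

\begin{corollary}\label{cor:local}
Let $G=G_i$, and order the surjections $\Gal(\overline{\Q}/\Q)\to G$ by discriminant. Up to conjugacy, their restrictions to any finitely many places are asymptotically independent, and the law at $v$ is $\mu_v(\cdot)/\mu_v(1)$. No number field other than $\Q$ lies in a positive proportion of the fields in $\mathcal{F}(G;X)$ as $X\to\infty$.
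\end{corollary}

\subsection{Main Results}

Write $\Gamma$ for the absolute Galois group of $\Q$ and $\Gamma_v$ for a decomposition group at $v$. For $\phi\in\Hom(\Gamma_p,G)$, let $\Ht_p(\phi)$ be the square of the root discriminant of the extension of $\Q_p$ cut out by $\phi$. It depends only on the restriction of $\phi$ to inertia, it does not increase when we pass to a quotient of $G$, and
\begin{equation}\label{eq:tame}
\Ht_p(\phi)=p^{2-2/e}\qquad\text{if $\phi$ is tame with ramification index $e$.}
\end{equation}
Put $\Ht_\infty=1$ and $\Ht=\prod_p\Ht_p$. A surjection $\pi\colon\Gamma\to G$ with fixed field $M$ then has $\Ht(\pi)=|\disc M|^{2/|G|}$. We let $\Sur(G;Y)$ be the set of such surjections with $\Ht(\pi)\le Y$, and we always write $L=\log Y$.

The induction has to carry local weights. A \emph{weight of type $(B,y)$} is a product $F(\pi)=\prod_vF_v(\pi|_{\Gamma_v})$ of conjugation invariant functions $F_v\colon\Hom(\Gamma_v,G)\to[0,B]$ such that
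\begin{itemize}
\item $F_p=1$ for $p>y$;
\item for $p\nmid|G|$ we have $|F_p(\phi)-1|\le Bp^{-1/B}$ for all $\phi$, and $|F_p(\phi)-1|\le B/p$ for unramified $\phi$.
\end{itemize}
Its local and global masses are
\begin{equation}\label{eq:mass}
\mu_v(F)=\frac1{|G|}\sum_{\phi\in\Hom(\Gamma_v,G)}\frac{F_v(\phi)}{\Ht_v(\phi)},\qquad
\mu(F)=\mu_\infty(F)\prod_p\Bigl(1-\frac1p\Bigr)^{b(G)}\mu_p(F).
\end{equation}
The product converges, since \eqref{eq:tame} gives $\mu_p(1)=1+b(G)/p+O(p^{-4/3})$.

We say that $G$ is \emph{equidistributed with constant $\kappa$} if for each $B\ge1$ there is an $\epsilon\in(0,1)$ such that
\begin{equation}\label{eq:equi}
\sum_{\pi\in\Sur(G;Y)}F(\pi)=\frac{\kappa\,\mu(F)}{(b(G)-1)!}\,YL^{b(G)-1}+O\bigl(YL^{b(G)-1-\epsilon}\bigr)
\end{equation}
uniformly for $Y\ge3$ and all weights $F$ of type $(B,\exp(L^\epsilon))$.

Finally, let $m_1=m_1(\pi)$ be the product of the primes $p\nmid|G|$ at which $\pi$ has ramification index $2$. Let $m_2=m_2(\pi)$ be the product of those at which the index is at least $3$.

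\begin{theorem}\label{thm:step}
Let $G$ be a finite group with a normal subgroup of odd order whose quotient $N$ is a nontrivial $2$-group. Let $V=\F_2[N]^r$ and $u=|V|^{1/2}+1$. Assume that the following hold.
\begin{enumerate}
\item The group $G$ is equidistributed with constant $\kappa$.
\item There is a $\beta\ge0$ with $\beta+1\le(|V|-2)/(2|N|)$ such that, for every $C\ge1$,
\[
\sum_{\pi\in\Sur(G;Y)}\frac{u^{\omega(m_1)}C^{\omega(m_2)}}{\Ht(\pi)}\ll_C L^{\beta}.
\]
\item There is a $\delta>0$ such that, for every $C\ge1$ and uniformly in $q$,
\[
\sum_{\substack{\pi\in\Sur(G;Y)\\ q\mid m_1m_2}}\frac{C^{\omega(m_1m_2)}}{\Ht(\pi)}\ll_C q^{-\delta}L^{O_C(1)}.
\]
\end{enumerate}
Then $V\rtimes G$ is equidistributed with constant $2^{-r}|V|\kappa$.
\end{theorem}

Hypotheses (2) and (3) allow large losses in the power of the logarithm, so crude estimates are enough to verify them. Our second theorem supplies these estimates and starts the induction.

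\begin{theorem}\label{thm:cubic}
\begin{enumerate}[(i)]
\item Let $G=C_3\rtimes N$, where $N$ is a $2$-group acting nontrivially. Then hypothesis (3) holds, and for all $u,C\ge1$ we have
\[
\sum_{\pi\in\Sur(G;Y)}\frac{u^{\omega(m_1)}C^{\omega(m_2)}m_2^{1/6}}{\Ht(\pi)}\ll_{u,C}L^{(|N|-1)u+2}.
\]
\item The group $S_3$ is equidistributed with constant $3$.
\end{enumerate}
\end{theorem}

\begin{remark}
These results are unconditional, but they fall well short of the general problem. The groups \eqref{eq:tower} are special, the base field is $\Q$, and the error term saves only a power of a logarithm. We prove no new bound for torsion in class groups, which is the main obstacle left open in \cite{ALOWW}. Our theorems complement that paper and do not imply its results.
\end{remark}

\subsection{Method of Proof}

As in \cite{ALOWW}, we fix $\pi\colon\Gamma\to G$ and count its lifts with the Poisson summation formula of Alberts and O'Dorney \cite{AO}. The frequencies are classes $h$ in a dual Selmer group. In \cite{ALOWW} every frequency is bounded by the frequency $h=0$. This loses a factor of the size of the Selmer group, which cannot be afforded at the critical exponent.

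We compare two powers of $\log Y$. A nonzero frequency cuts out a proper extension of the splitting field of $V$. Each prime that splits in the smaller field but not in the larger one has a much smaller Euler factor, and together these primes save about $|V|/(2|N|)$ logarithms. On the other hand, because $V$ is free, a prime with ramification index $2$ enlarges the Selmer group by a factor of at most $|V|^{1/2}$. The sum over all frequencies therefore costs only about $|N||V|^{1/2}$ logarithms, and the saving wins when $V$ is large. No cancellation between different $\pi$ is needed in these terms. This is what allows the count to be weighted by the $3$-torsion in the class group of a quadratic subfield.

\subsection{History of the Non-concentrated Case}

The table in \cite[\S1.4]{ALOWW} records the non-concentrated groups for which an asymptotic by discriminant was then available: the elementary abelian groups, $S_n$ for $n\le5$, and $S_3$ in degree $6$. Three more have been added in the regular representation: $D_4$ by Shankar and Varma \cite{SV}, $D_6$ by Koymans, Lemke Oliver, Sofos and Thorne \cite{KLOST}, and the group 16T11 by Alberts and Bucur \cite{AB}. Alberts and Bucur also treat infinitely many non-concentrated nilpotent groups under a hypothesis of Lindel\"of type. These three papers are the closest to ours. The group $D_4=\F_2[C_2]\rtimes C_2$ is the smallest instance of our construction, but its module is too small for hypothesis (2).

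Several of our tools are adapted from elsewhere. Lemma \ref{lem:bad} is a simple case of the large sieve for $L$-functions, in the spirit of Duke--Kowalski \cite{DK} and Thorner--Zaman \cite{TZ}. Bounds for $2$-torsion in $2$-extensions in terms of the ramified primes appear in work of Kl\"uners and Wang \cite{KW}. Lemma \ref{lem:h3}(i) follows an argument of Erd\H{o}s \cite{Erdos}, and sharper bounds of this kind are due to Chan, Koymans, Pagano and Sofos \cite{CKPS}.

\subsection{Layout of the Paper}

Section \ref{sec:two} contains two lemmas on $2$-extensions. Section \ref{sec:fiber} counts the lifts of a single $\pi$, and Section \ref{sec:step} adds the fibers to prove Theorem \ref{thm:step}. Theorem \ref{thm:cubic} is proved in Section \ref{sec:cubic}, and the corollaries in Section \ref{sec:examples}.

\subsection{Notation}

All homomorphisms and cocycles are continuous. For each odd prime $p$ we fix an element $\tau_p$ of the inertia group $I_p\subset\Gamma_p$ that generates its tame quotient. The number of distinct prime factors of $m$ is $\omega(m)$. Implied constants may depend on every fixed parameter, but never on $Y$, $\pi$, $h$, $q$, or the choice of a weight of a given type. We assume throughout that $Y$ is large.

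\section{Frobenius Elements in $2$-Extensions}\label{sec:two}

Fix $\sigma_1,\sigma_2\in\Gamma$ whose images generate $\Gal(\Q(\zeta_8)/\Q)$.

\begin{lemma}\label{lem:gen}
A homomorphism from $\Gamma$ to a finite $2$-group is determined by its values at $\sigma_1$, $\sigma_2$ and the $\tau_p$.
\end{lemma}

\begin{proof}
These elements generate every finite $2$-quotient of $\Gamma$. Otherwise they would all fix some quadratic field. That field would be unramified at every odd prime, hence contained in $\Q(\zeta_8)$, which contradicts the choice of $\sigma_1,\sigma_2$. Now apply this to the product of two homomorphisms with the same values.
\end{proof}

Fix $D,A\ge1$ and $\epsilon\in(0,1)$, and put $y=\exp(L^\epsilon)$. We consider the characters $\chi$ of those nontrivial irreducible complex representations of $\Gamma$ whose image is a $2$-group of order at most $D$. Let $q(\chi)$ be the product of the ramified primes. Set $\chi(p)=\chi(\Fr_p)$ if $p\nmid q(\chi)$, and $\chi(p)=0$ otherwise. We call $\chi$ \emph{bad} if
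\[
\Bigl|\sum_{y<p\le t}\chi(p)\Bigr|>tL^{-A}\qquad\text{for some }t\in[y,Y].
\]

\begin{lemma}\label{lem:bad}
For all $\delta,A'>0$ we have
\[
\sum_{\chi\ \mathrm{bad},\ q(\chi)\le Y^3}q(\chi)^{-\delta}\ll L^{-A'}.
\]
\end{lemma}

\begin{proof}
Suppose first that $q(\chi)\le L^{A_1}$, with $A_1$ fixed. The field cut out by $\chi$ has bounded degree and discriminant $L^{O(1)}$. For $t\ge y$, the Chebotarev theorem of Lagarias--Odlyzko \cite{LO} bounds $\sum_{p\le t}\chi(p)$ by $O(t^{\rho}+te^{-c\sqrt{\log t}})$, where $\rho$ is the possible exceptional zero. By Stark \cite{Stark}, a real zero this close to $1$ either is at distance $\gg1/\log L$ from $1$ or comes from a quadratic subfield. So Siegel's theorem gives $1-\rho\gg L^{-\epsilon/2}$. Hence no such $\chi$ is bad.

It is now enough to show that, for $2\le Q\le Y^3$,
\begin{equation}\label{eq:badcount}
\#\{\chi\text{ bad}:q(\chi)\le Q\}\ll Q^{\delta/2}L^{O_{A,D}(1)},
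\end{equation}
since we may then sum dyadically over $Q\ge L^{A_1}$ with $A_1$ large.

Extend $\chi$ multiplicatively to squarefree integers, and by zero to all others. For $\chi\ne\chi'$ with $q(\chi),q(\chi')\le Q$, the series $\sum_k\chi(k)\overline{\chi'(k)}k^{-s}$ is the Artin $L$-function of $\chi\overline{\chi'}$ times an Euler product that is holomorphic and $\ll Q^{O(1)}$ on $\Re s\ge3/4$. Since $2$-groups are monomial, this $L$-function is a product of entire Hecke $L$-functions of conductor $\ll Q^{O(1)}$. Shifting a contour gives
\[
\sum_k\chi(k)\overline{\chi'(k)}e^{-k/Z}\ll Z^{3/4}Q^{O(1)}.
\]
For $\chi=\chi'$ the sum is trivially $\ll Z(\log Z)^{D}$. There are $O(Q^2)$ characters, by Lemma \ref{lem:gen}. By duality there is therefore a $C_1=C_1(D)$ such that
\begin{equation}\label{eq:ls}
\sum_{q(\chi)\le Q}\Bigl|\sum_{k\le Z}c_k\chi(k)\Bigr|^2\ll Z(\log Z)^{D}\sum_k|c_k|^2\qquad(Z\ge Q^{C_1}).
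\end{equation}

Put $\Delta=L^{-A-1}$, and cover $(y,Y]$ by $O(L/\Delta)$ consecutive intervals $I=(P,(1+\Delta)P]$. If $\chi$ is bad, then $\Sigma=\sum_{p\in I}\chi(p)$ satisfies $|\Sigma|>\Delta^2P$ for one of them. Fix this interval, and let $j\ge1$ be least with $P^j\ge Q^{C_1}$.

Let $E_j$ be the $j$th elementary symmetric function of the numbers $\chi(p)$, $p\in I$. Then $j!E_j$ is a signed sum, over $S_j$, of products of power sums indexed by cycles. The identity contributes $\Sigma^j$. The $l$th power sum has modulus at most $D^lP$, so a permutation with $j-i$ cycles contributes at most $|\Sigma|^j(D^2P/|\Sigma|^2)^i$. There are at most $j^{2i}$ such permutations. Since $j\ll L$ and $P\ge y$, we have $j^2D^2P/|\Sigma|^2=o(1)$, and hence $j!|E_j|\ge|\Sigma|^j/2$.

Apply \eqref{eq:ls} with $Z=(2P)^j$ to the indicator function of the products of $j$ distinct primes of $I$. The number of characters with $|\Sigma|>\Delta^2P$ is then
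\[
\ll L^D(2j^2\Delta^{-4})^j\ll L^{O_{A,D}(j)}.
\]
As $j\le1+C_1(\log Q)/L^\epsilon$, this proves \eqref{eq:badcount}.
\end{proof}

Call a Galois $2$-extension of $\Q$ of degree at most $D$ \emph{good} if none of its nontrivial irreducible characters is bad. Let $\psi$ be a bounded class function on the Galois group of a good field, with mean $\bar\psi$. Expanding $\psi$ in characters gives, for $y\le t\le Y$,
\begin{equation}\label{eq:good}
\sideset{}{'}\sum_{y<p\le t}\bigl(\psi(\Fr_p)-\bar\psi\bigr)\ll tL^{-A},\qquad
\sideset{}{'}\prod_{y<p\le Y}\Bigl(1+\frac{\psi(\Fr_p)}p\Bigr)\ll L^{\bar\psi}\quad\text{if }\psi\ge0.
\end{equation}
Here the dash omits any set of $O(L)$ primes that contains the ramified primes exceeding $y$.

\section{Counting in a Fiber}\label{sec:fiber}

We keep the notation of Theorem \ref{thm:step} and put $G'=V\rtimes G$. Every $2$-subgroup of $G$ embeds in $N$, so $V$ is free over it. Hence $H^1(H,V)=0$ for every subgroup $H\le G$. In particular, the involutions of $G'$ above a given involution of $G$ are all conjugate under $V$. It follows that
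\begin{equation}\label{eq:b}
b(G')=b(G)+\lambda,\qquad \lambda:=\frac1{|N|}\sum_{g\in N}(|V^g|-1),
\end{equation}
where $\lambda$ is the number of nonzero orbits in $V$. By hypothesis (2) we have $\lambda\ge2$ and
\begin{equation}\label{eq:gap}
\beta+\gamma\le\lambda-1,\qquad \gamma:=\lambda-\frac{|V|-2}{2|N|}.
\end{equation}

Fix $B$, and let $F'$ be a weight for $G'$ of type $(B,y)$, where $y=\exp(L^\epsilon)$. We use the terminology of Section \ref{sec:two} with $D=|V||N|$. In this section and the next, $C$ denotes a constant that may change from line to line. It depends only on $G$, $r$ and $B$, and not on $A$ or $\epsilon$.

\subsection{Poisson summation}

Fix $\pi\in\Sur(G;Y)$ and put $x=Y/\Ht(\pi)$. Let $K$ be the $N$-extension determined by $\pi$, and let $\Gamma$ act on $V$ through $\pi$. The lifts of $\pi$ to $G'$ are the pointwise products $f*\pi$ with $f\in Z^1(\Gamma,V)$. Those of height at most $Y$ are unramified outside $S=\{p\le Y\}\cup\{\infty\}$.

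The dual module $V^*=\Hom(V,\{\pm1\})$ is isomorphic to $V$. For a class $h\in H^1(\Gamma,V^*)$ unramified outside $S$, and for $v\in S$, set
\[
W_v(h)=\frac1{|V|}\sum_{f\in Z^1(\Gamma_v,V)}\langle f,h\rangle_v\,F'_v(f*\pi)\Bigl(\frac{\Ht_v(f*\pi)}{\Ht_v(\pi)}\Bigr)^{-s},
\]
where $\langle\,,\rangle_v\in\{\pm1\}$ is the local Tate pairing. This is a finite sum $\sum_z a_zz^{-s}$ over real numbers $z\ge1$. For any such series we write $\|\cdot\|_\sigma=\sum_z|a_z|z^{-\sigma}$, and we abbreviate $\|\cdot\|_1$ to $\|\cdot\|$.

Written in terms of cocycles, the Poisson summation formula \cite[Theorem 2.3]{AO} says that
\[
\sum_{f}F'(f*\pi)\Bigl(\frac{\Ht(f*\pi)}{\Ht(\pi)}\Bigr)^{-s}=\frac{|V|}{|H^0(\Gamma,V^*)|}\sum_h\prod_{v\in S}W_v(h),
\]
where $f$ and $h$ run over the finitely many cocycles and classes unramified outside $S$. Let $T(\pi,h)$ be the sum of the coefficients of $\prod_{v\in S}W_v(h)$ over $z\le x$. Since $|H^0(\Gamma,V^*)|=2^r$, we obtain
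\begin{equation}\label{eq:poisson}
\sum_{\substack{f\in Z^1(\Gamma,V)\\ \Ht(f*\pi)\le Y}}F'(f*\pi)=\frac{|V|}{2^r}\sum_hT(\pi,h),
\qquad |T(\pi,h)|\le x\prod_{v\in S}\|W_v(h)\|.
\end{equation}

At infinity and at the primes dividing $|G|$ we use only that $\|W_v(h)\|_\sigma\le C$ for $\sigma\ge0$. For the remaining primes, put $\eta=\min(1/B,1/|G|)$, and let $\one_p(h)$ be $1$ if $h$ is unramified at $p$ and $0$ otherwise.

\begin{lemma}\label{lem:local}
Let $p\le Y$ with $p\nmid|G|$, and let $1/2\le\sigma\le1$.
\begin{enumerate}[(i)]
\item If $p\mid m_1m_2$, then $\Ht_p(f*\pi)\ge p^\eta\Ht_p(\pi)$ whenever the class of $f$ is ramified, and $\|W_p(h)-\one_p(h)\|_\sigma\le Cp^{-\eta\sigma}$.
\item If $p\nmid m_1m_2$, then $\|W_p(h)-\one_p(h)\|_\sigma\le Cp^{-\sigma}$.
\item If $p>y$, then $W_p(h)=0$ unless $h$ is unramified at $p$. If $h$ is unramified and also $p\nmid m_1m_2$, then
\[
W_p(h)=1+c_p(h)p^{-s},\qquad c_p(h)=\begin{cases}|V^{\Fr_p}|-1&\text{if }h|_{\Gamma_p}=0,\\ -1&\text{otherwise.}\end{cases}
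\]
\end{enumerate}
\end{lemma}

\begin{proof}
There are exactly $|V|$ local cocycles with unramified class, and they do not change the height. As $p$ is odd, the unramified classes of $V$ and $V^*$ are exact annihilators of each other. These cocycles therefore contribute $\one_p(h)$ to $W_p(h)$, with an error of at most $Bp^{-1/B}$ in case (i) and $B/p$ in case (ii).

Now let $f$ have ramified class, and let $e=|\pi(I_p)|$. Since $H^1(\pi(I_p),V)=0$, the restriction $f|_{I_p}$ does not factor through $\pi(I_p)$. So $f*\pi$ has ramification index at least $2e$, and by \eqref{eq:tame} the height grows by a factor of at least $p^{1/e}$. This proves (i) and (ii).

For $p>y$ we have $F'_p=1$, and the height is invariant under adding an unramified class to $f$. This gives the first claim in (iii). If $e=1$, every ramified $f$ multiplies the height by exactly $p$. The formula then follows from orthogonality and the equality $|Z^1(\Gamma_p,V)|=|V||V^{\Fr_p}|$.
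\end{proof}

\subsection{The zero frequency}

Define local weights for $G$ by
\[
F_\infty=W_\infty(0),\qquad F_p=\Bigl(1-\frac1p\Bigr)^\lambda W_p(0)\Big|_{s=1}\quad(p\le y),\qquad F_p=1\quad(p>y).
\]
These expressions involve only $\pi|_{\Gamma_v}$, and they make sense for every local homomorphism. By the proof of Lemma \ref{lem:local}, $F$ is a weight of type $(B_1,y)$, where $B_1$ depends only on $G$, $r$ and $B$. For a sufficiently large fixed $C_0$, put
\[
R(\pi)=\prod_{p\mid m_1m_2}(1+C_0p^{-\eta/2}),
\]
so that $F(\pi)\ll L^{C\epsilon}R(\pi)$. Let $g(t)=t^{\lambda-1}/(\lambda-1)!$.

\begin{lemma}\label{lem:zero}
If $A$ is large enough in terms of $G$, $r$ and $B$, and $K$ is good, then
\[
T(\pi,0)=F(\pi)\,x\,g(\log x)+O\bigl(xR(\pi)L^{\lambda-2+C\epsilon}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of primes in $(y,Y]$ that do not divide $m_1m_2$. Define $E_1$ and $E_2$ by
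\[
\prod_{v\in S}W_v(0)=E_1E_2\prod_{p\le Y}(1-p^{-s})^{-\lambda},\qquad
E_1=\prod_{p\in\mathcal P}\bigl(1+(c_p(0)-\lambda)p^{-s}\bigr).
\]
At $p\in\mathcal P$ the Euler factor of $E_2$ has no term in $p^{-s}$. At the other primes it is $(1-p^{-s})^\lambda W_p(0)$. Take $\sigma=1-1/\log y$, so that $p^{-\sigma}\ll1/p$ for $p\le y$. Lemma \ref{lem:local} then gives
\begin{equation}\label{eq:E2}
\|E_2\|_\sigma\ll L^{C\epsilon}R(\pi),\qquad E_2|_{s=1}=F(\pi)\bigl(1+O(Ly^{-\eta})\bigr).
\end{equation}

Write $E_1=\sum_k e_1(k)k^{-s}$. For $k>1$ write $k=pk'$, where $p$ is the largest prime factor of $k$. The class function $c_p(0)$ has mean $\lambda$, so summing over $p$ first and using \eqref{eq:good} gives
\[
\sum_{1<k\le t}e_1(k)\ll tL^{-A}\|E_1\|\ll tL^{C-A}\qquad(t\le Y).
\]
Replacing $E_1$ by $1$ therefore changes $T(\pi,0)$ by $O(xR(\pi)L^{C-A})$. This is acceptable for large $A$.

Let $d_\lambda$ be the $\lambda$-fold divisor function. For every real $z\ge1$,
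\[
\sum_{k\le x/z}d_\lambda(k)=\frac xz\Bigl(g(\log x)+O\bigl((1+\log z)L^{\lambda-2}\bigr)\Bigr).
\]
This is classical for $z\le x$ and trivial for $z>x$. Sum it against the coefficients of $E_2$, use $1+\log z\ll z^{1/\log y}\log y$, and apply \eqref{eq:E2}.
\end{proof}

We fix such an $A$ from now on.

\subsection{Nonzero frequencies and proper subgroups}

By Lemma \ref{lem:local}(iii) we need only consider classes $h$ that are unramified at all $p>y$. A cocycle representing $h$ defines a homomorphism $\Gamma\to V^*\rtimes N$, and we let $K_h\supseteq K$ be its fixed field. Let $m_3(h)$ be the product of the primes $p\nmid|G|m_1m_2$ at which $h$ ramifies. Let $U(\pi)$ be the contribution of the non-surjective lifts to the left side of \eqref{eq:poisson}.

\begin{lemma}\label{lem:nonzero}
\begin{enumerate}[(i)]
\item We have
\[
\sum_{h\ne0,\ K_h\ \mathrm{good}}|T(\pi,h)|\ll x\,u^{\omega(m_1)}C^{\omega(m_2)}L^{\gamma+C\epsilon}.
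\]
If $K$ is good, the same bound holds for $U(\pi)$.
\item With no assumption of goodness, $U(\pi)\ll xL^CC^{\omega(m_1m_2)}$ and
\[
\sum_{m_3(h)=m}|T(\pi,h)|\ll xL^CC^{\omega(m_1m_2m)}/m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\ne0$. Since $H^1(N,V^*)=0$, we have $[K_h:K]\ge2$. The nontrivial elements of $\Gal(K_h/K)$ thus make up a proportion at least $1/(2|N|)$ of $\Gal(K_h/\Q)$. When $\Fr_p$ is such an element, $|c_p(h)|=1$ while $c_p(0)=|V|-1$. In every case $|c_p(h)|\le c_p(0)$. So $|c_p(h)|$ is majorized by a class function of mean at most $\gamma$. If $K_h$ is good, \eqref{eq:good} gives
\begin{equation}\label{eq:saving}
\prod_{p\in\mathcal P}\|W_p(h)\|\ll L^\gamma .
\end{equation}

Next we sum the product of the remaining local norms over $h$. By Lemma \ref{lem:gen}, a cocycle is determined up to $O(1)$ choices by its values at the $\tau_p$ with $p\nmid|G|$. It vanishes at $\tau_p$ when $p\in\mathcal P$ or $p>Y$. Using Lemma \ref{lem:local}, we bound the total weight of the possible values at each of the other primes.
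\begin{itemize}
\item If $p\mid m_1$, then $\tau_p$ acts as an involution on the free module $V^*$. The unramified values form the subspace $(\tau_p-1)V^*$, of order $|V|^{1/2}$. The total is at most $|V|^{1/2}+Cp^{-\eta}$, which is at most $u$ for all but boundedly many $p$.
\item If $p\mid m_2$, the total is at most $C$.
\item If $p\le y$ and $p\nmid m_1m_2$, the value $0$ has weight at most $1+C/p$, and the other values together have weight at most $C/p$.
\end{itemize}
The product of these totals is $\ll u^{\omega(m_1)}C^{\omega(m_2)}L^{C\epsilon}$. With \eqref{eq:poisson} and \eqref{eq:saving}, this proves the first claim in (i). Replacing \eqref{eq:saving} by the trivial bound $L^C$ gives the second claim in (ii).

Now suppose that $f*\pi$ is not surjective. Its image meets $V$ in a proper submodule, which lies in a maximal submodule $V_0$. As $N$ is a $2$-group, $V/V_0$ is the trivial module of order $2$. The image of $f*\pi$ in $(V/V_0)\times G$ is the graph of a homomorphism $G\to V/V_0$. At a prime $p\nmid|G|m_1m_2$ we therefore have $f(\tau_p)\in V_0$, and the tame relation shows that $f(\tau_p)$ is fixed by $\Fr_p$.

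We bound $U(\pi)$ by $x\sum_fF'(f*\pi)\Ht(\pi)/\Ht(f*\pi)$. For each of the $O(1)$ choices of $V_0$, we sum over the values $f(\tau_p)$ as before. The three bounds listed above hold again. A prime $p\in\mathcal P$ now contributes at most $1+(|V_0^{\Fr_p}|-1)/p$. Comparing the terms $g=1$ in \eqref{eq:b}, the function $|V_0^g|-1$ has mean at most $\lambda-|V|/(2|N|)\le\gamma$ on $N$. So the product over $\mathcal P$ is $\ll L^\gamma$ if $K$ is good, and $\ll L^C$ in any case.
\end{proof}

\section{The Inductive Step}\label{sec:step}

We first show that fields which are not good can be ignored. Let $\mathcal E$ be the set of pairs $(\pi,m)$ such that $\pi\in\Sur(G;Y)$, the integer $m$ is squarefree with all prime factors at most $y$, and $q(\chi)$ divides $|G|m_1m_2m$ for some bad $\chi$. If $K_h$ is not good then $(\pi,m_3(h))\in\mathcal E$, and if $K$ is not good then $(\pi,1)\in\mathcal E$.

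\begin{lemma}\label{lem:exceptional}
For every fixed $C$ we have
\[
\sum_{(\pi,m)\in\mathcal E}\frac{C^{\omega(m_1m_2m)}}{\Ht(\pi)\,m}\ll L^{-C}.
\]
\end{lemma}

\begin{proof}
In the terms with $m>Y$, insert the factor $(m/Y)^{1/\log y}\ge1$. By hypothesis (3) with $q=1$, these terms contribute $\ll L^{O(1)}\exp(-L^{1-\epsilon})$.

In the other terms $q(\chi)\le Y^3$. Fix $\chi$, and let $q$ be the part of $q(\chi)$ prime to $|G|$. Then $q=q_1q_2$ with $q_1\mid m_1m_2$ and $q_2\mid m$. We may assume $\delta\le1/2$ in hypothesis (3). The pairs belonging to $\chi$ then contribute
\[
\ll L^{O(1)}\sum_{q_1q_2=q}q_1^{-\delta}q_2^{-1/2}\ll L^{O(1)}q(\chi)^{-\delta/2}.
\]
Lemma \ref{lem:bad} bounds the sum over $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Write $b=b(G)$ and $b'=b+\lambda$. We begin with the bound
\begin{equation}\label{eq:R}
\sum_{\pi\in\Sur(G;t)}R(\pi)\ll t(\log 2t)^{b-1}\qquad(t\ge1).
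\end{equation}
For any fixed $\epsilon'>0$, the primes exceeding $\exp((\log t)^{\epsilon'})$ contribute a bounded factor to $R(\pi)$, since only $O(\log t)$ of them ramify. The product over the other primes is a weight whose mass is bounded independently of $t$. So \eqref{eq:R} follows from hypothesis (1).

Every element of $\Sur(G';Y)$ lifts a unique $\pi\in\Sur(G;Y)$. By \eqref{eq:poisson},
\[
\sum_{\phi\in\Sur(G';Y)}F'(\phi)=\sum_{\pi\in\Sur(G;Y)}\Bigl(\frac{|V|}{2^r}\sum_hT(\pi,h)-U(\pi)\Bigr).
\]
The terms $T(\pi,h)$ with $K_h$ not good, and the terms $U(\pi)$ with $K$ not good, contribute $O(Y)$ by Lemmas \ref{lem:nonzero}(ii) and \ref{lem:exceptional}. The remaining terms with $h\ne0$ and the remaining $U(\pi)$ contribute
\[
\ll YL^{\beta+\gamma+C\epsilon}\le YL^{\lambda-1+C\epsilon}\le YL^{b'-2+C\epsilon},
\]
by Lemma \ref{lem:nonzero}(i), hypothesis (2) and \eqref{eq:gap}.

To the terms that are left we apply Lemma \ref{lem:zero}, summing its error term with \eqref{eq:R}. Lemma \ref{lem:exceptional} lets us restore the main terms of those $\pi$ for which $K$ is not good. Thus
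\begin{equation}\label{eq:almost}
\sum_{\phi\in\Sur(G';Y)}F'(\phi)=\frac{|V|}{2^r}\,Y\sum_{\pi\in\Sur(G;Y)}\frac{F(\pi)}{\Ht(\pi)}\,g\Bigl(\log\frac Y{\Ht(\pi)}\Bigr)+O\bigl(YL^{b'-2+C\epsilon}\bigr).
\end{equation}

Let $\Phi(t)=\sum_{\pi\in\Sur(G;t)}F(\pi)$. Since $g(0)=0$, the sum on the right of \eqref{eq:almost} equals
\[
\int_0^L e^{-w}\Phi(e^w)\,(g+g')(L-w)\,dw .
\]
Let $\epsilon_1$ be the exponent that \eqref{eq:equi} provides for $G$ and $B_1$, and require $\epsilon\le\epsilon_1/2$. Then \eqref{eq:equi} applies to $\Phi(e^w)$ for $w\ge L^{1/2}$. For smaller $w$ we use \eqref{eq:R} and $F\ll L^{C\epsilon}R$. Noting that $\mu(F)\ll L^{C\epsilon}$, we find that the integral is
\begin{align*}
&\frac{\kappa\,\mu(F)}{(b-1)!}\int_0^Lw^{b-1}g(L-w)\,dw+O\bigl(L^{b'-1-\epsilon_1}+L^{b'-3/2+C\epsilon}\bigr)\\
&\qquad=\frac{\kappa\,\mu(F)}{(b'-1)!}L^{b'-1}+O\bigl(L^{b'-1-\epsilon_1}+L^{b'-3/2+C\epsilon}\bigr).
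\end{align*}

Sorting the local homomorphisms to $G'$ by their images in $G$ shows that $\mu_\infty(F)=\mu_\infty(F')$, and that $\mu_p(F)=(1-1/p)^\lambda\mu_p(F')$ for $p\le y$. The normalized factors at $p>y$ are $1+O(p^{-4/3})$ for both groups. Hence $\mu(F')=\mu(F)+O(L^{C}y^{-1/3})$.

Neither $C$ nor $\epsilon_1$ depends on $\epsilon$, so we may choose $\epsilon\le\epsilon_1/2$ with $(C+1)\epsilon\le1/2$. This gives \eqref{eq:equi} for $G'$, with constant $2^{-r}|V|\kappa$.
\end{proof}

\section{Extensions with a Cubic Subfield}\label{sec:cubic}

For a homomorphism $\phi$ from $\Gamma$ or $\Gamma_v$ to $S_3$, let $\mathcal D(\phi)$ or $\mathcal D_v(\phi)$ be the norm of the discriminant of the associated cubic algebra, with $\mathcal D_\infty=1$. Let $\nu_v$ be the local mass defined as in \eqref{eq:mass}, with $\mathcal D_v$ in place of $\Ht_v$.

We use the Davenport--Heilbronn theorem with local conditions, in the following weak form of \cite[Theorem 1.3]{TT}. Let $k$ be squarefree, and let $\theta_v$ be conjugation invariant functions on $\Hom(\Gamma_v,S_3)$ with $|\theta_v|\le1$ and $\theta_p=1$ for $p\nmid k$. Then
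\begin{equation}\label{eq:TT}
\sum_{\substack{\pi\colon\Gamma\twoheadrightarrow S_3\\ \mathcal D(\pi)\le X}}\prod_v\theta_v(\pi)=3X\,\nu_\infty(\theta)\prod_p\Bigl(1-\frac1p\Bigr)\nu_p(\theta)+O\bigl(k^{O(1)}X^{5/6}\bigr).
\end{equation}

\subsection{Upper bounds}

Below, $d$ runs over quadratic discriminants, and $h_3(d)$ is the order of the $3$-torsion in the class group of $\Q(\sqrt d)$. Thus $(h_3(d)-1)/2$ is the number of cubic fields of discriminant $d$.

\begin{lemma}\label{lem:h3}
Let $J\ge1$ be fixed, and let $q$ be squarefree and prime to $6$. For $X\ge 2$ we have
\begin{enumerate}[(i)]
\item $\sum_{|d|\le X}h_3(d)J^{\omega(d)}\ll X(\log X)^J$;
\item $\sum_{|d|\le X,\ q\mid d}h_3(d)J^{\omega(d)}\ll q^{-1/10}X(\log X)^{O_J(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A prime $p\ge5$ ramifies in a cubic field with probability $(p+1)/(p^2+p+1)\le1/p$. By \eqref{eq:TT} there is therefore an $\alpha>0$ such that
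\[
\sum_{|d|\le X,\ m\mid d}h_3(d)\ll X/m
\]
for all squarefree $m\le X^\alpha$ prime to $6$.

List the prime factors $p\ge5$ of $d$ in increasing order. Let $m$ be the longest initial product not exceeding $X^\alpha$, and let $j$ be the number of primes left over. The discriminants with $j\le2/\alpha$ contribute $\ll X\sum_mJ^{\omega(m)}/m\ll X(\log X)^J$.

If $j>2/\alpha$, the first leftover prime is at most $X^{1/j}$. So $m>X^{\alpha/2}$, and all prime factors of $m$ are at most $X^{1/j}$. Put $\sigma=Hj/\log X$ for a constant $H$. These discriminants contribute
\[
\ll XJ^je^{-Hj\alpha/2}\prod_{p\le X^{1/j}}(1+Jp^{\sigma-1})\ll_H X(\log X)^J(Je^{-H\alpha/2})^j,
\]
because $p^\sigma\le1+e^Hj\log p/\log X$ in this range. For large $H$ the sum over $j$ converges.

(ii) By (i) and the Cauchy--Schwarz inequality, it suffices to show that $\ll q^{-1/5}X\log X$ cubic fields have discriminant divisible by $q$ and of absolute value at most $X$. We may assume $q\le X$.

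Such a field corresponds to a class of irreducible integral binary cubic forms with the same discriminant. Reduction to a Siegel set gives a representative whose coefficients satisfy
\[
a_i\ll X^{1/4}t^{2i-3}\qquad(0\le i\le3)
\]
for some $t\in\{1,2,4,\ldots\}$. As $a_0\ne0$, we have $t^3\ll X^{1/4}$. The discriminant is quadratic in $a_3$ with leading coefficient $-27a_0^2$. For given $a_0,a_1,a_2$, the coefficient $a_3$ therefore lies in at most $2^{\omega(q)}$ classes modulo $q/(q,a_0)$. The mean of $(q,a_0)$ over nonzero $a_0$ is at most $2^{\omega(q)}$. So each of the $O(\log X)$ values of $t$ gives
\[
\ll4^{\omega(q)}(X/q+X^{3/4})\ll q^{-1/5}X
\]
forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}(i)]
The group $G$ is the fiber product of $N$ and $S_3$ over $C_2$. Let $d$ be the discriminant of the quadratic field that $\pi$ attaches to this $C_2$. Then $d\mid24m_1m_2$, and $\Ht(\pi)\ge m_1m_2^{4/3}$.

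Fix $d$, $m_1$ and $m_2$. The $S_3$-component of $\pi$ restricts to a cubic character of $\Q(\sqrt d)$ unramified outside $6m_2$. By class field theory there are $\ll9^{\omega(m_2)}h_3(d)$ choices for it. By Lemma \ref{lem:gen}, the $N$-component is determined up to $O(1)$ choices by its values at the $\tau_p$ with $p\mid m_1m_2$. For $p\mid m_1$ this value is an involution, and it acts nontrivially on $C_3$ exactly when $p\mid d$.

Suppose that $j_1$ involutions of $N$ act nontrivially and $j_0$ act trivially. The sum in the theorem is then
\[
\ll\sum_{|d|\le24Y}h_3(d)\prod_{p\mid d,\ p\ge5}\Bigl(\frac{j_1u}p+O(p^{-7/6})\Bigr)\prod_{p\le Y}\Bigl(1+\frac{j_0u}p+O(p^{-7/6})\Bigr).
\]
Lemma \ref{lem:h3}(i) with $J=j_1u+1$ and partial summation bound this by $L^{j_1u+2}L^{j_0u}$. This is the stated bound, since $j_0+j_1\le|N|-1$.

For hypothesis (3), write $q=q_1q_2$ with $q_1=(q,d)$, and use the same count. Lemma \ref{lem:h3}(ii) saves $q_1^{-1/10}$ in the sum over $d$. Forcing the primes of $q_2$ to ramify saves $O(q_2^{-1/2})$ in the last product. Summing over the factorizations of $q$ gives (3) with $\delta=1/20$.
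\end{proof}

\subsection{The base of the induction}

\begin{proof}[Proof of Theorem \ref{thm:cubic}(ii)]
We prove \eqref{eq:equi} with $\epsilon=1/2$, so $y=\exp(L^{1/2})$. Let $e_p$ denote the ramification index at $p$. For $p\ge5$ we have $\mathcal D_p=\Ht_p$ unless $e_p=3$, in which case $\mathcal D_p=p^{2/3}\Ht_p$.

Fix the conjugacy classes of $\pi$ at $2$, $3$ and $\infty$, and fix the value $k$ of $m_2$. The condition $\Ht(\pi)\le Y$ becomes $\mathcal D(\pi)\le c_0k^{2/3}Y$, where $c_0=\mathcal D_2\mathcal D_3/(\Ht_2\Ht_3)$. Put
\[
\theta_p=F_p\one_{e_p=3}\quad(p\mid k),\qquad \theta_p=F_p\one_{e_p\ne3}-1\quad(p\nmid6k).
\]
Then
\[
\one_{m_2=k}\prod_{p\ge5}F_p=\sum_m\prod_{p\mid km}\theta_p,
\]
where $m$ runs over squarefree integers prime to $6k$. We sum this identity over all $\pi$ with the fixed local classes and $\mathcal D(\pi)\le c_0k^{2/3}Y$. Every $\pi$ giving a nonzero term has $k\mid m_2$, and hence $\Ht(\pi)\le Y$.

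Fix a small $\alpha>0$. In the terms with $km>Y^\alpha$, insert the factor $(km/Y^\alpha)^{1/\log y}$. For each $\pi$,
\[
\sum_{k,m}\prod_{p\mid km}|\theta_p(\pi)|\,p^{1/\log y}\ll L^{O(1)}\,O(1)^{\omega(m_1m_2)}\,m_2^{1/6}.
\]
By part (i), these terms therefore contribute $\ll YL^{O(1)}\exp(-\alpha L^{1/2})$.

To each term with $km\le Y^\alpha$ we apply \eqref{eq:TT}, after rescaling the $\theta_p$. The errors total $O(Y^{9/10})$ if $\alpha$ is small enough.

It remains to add the main terms. For $p\mid k$ we have $p^{2/3}\nu_p(\theta)\ll p^{-4/3}$. For $p\mid m$ we have $\nu_p(\theta)\ll p^{-1}$ if $p\le y$, and $\nu_p(\theta)\ll p^{-2}$ if $p>y$. The same inserted factor thus allows us to extend the sum of the main terms to all $k$ and $m$. The result is an Euler product whose factor at $p\ge5$ is $1-1/p$ times
\[
\nu_p(1)+\nu_p(F_p\one_{e_p\ne3}-1)+p^{2/3}\nu_p(F_p\one_{e_p=3})=\mu_p(F).
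\]
Summing over the local classes at $2$, $3$ and $\infty$, we get $3\mu(F)Y+O(Y/L)$.
\end{proof}

\section{Examples}\label{sec:examples}

Let $N_i$ and $G_i$ be as in \eqref{eq:tower}, and put $V_i=\F_2[N_i]^{r_i}$. Then $G_{i+1}=V_i\rtimes G_i$, so each $G_i$ is generated by involutions and has $S_3$ as a quotient. If $Z$ is a central subgroup of order $2$ in a $2$-group $P$ and $P/Z$ embeds in $N_i$, then $P$ embeds in $\F_2[N_i]\rtimes N_i$ by the Kaloujnine--Krasner theorem. Hence every finite $2$-group embeds in some $N_i$, and the derived lengths of the $G_i$ are unbounded.

\begin{proof}[Proof of Corollary \ref{cor:count}]
We show by induction that $G_i$ is equidistributed with constant $|G_i|/|G_i^{\rm ab}|$. For $i=0$ this is Theorem \ref{thm:cubic}(ii).

Put $n=|N_i|$ and $w=|V_i|^{1/2}$. By Theorem \ref{thm:cubic}(i), the hypotheses of Theorem \ref{thm:step} hold for $G_i$ and $V_i$ as soon as
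\[
(n-1)(w+1)+3\le\frac{w^2-2}{2n}.
\]
For $i=0$ we have $n=2$ and $w=2^{r_0}\ge8$, and the inequality holds. For $i\ge1$ we have $n\ge128$ and $w\ge2^{n/2}\ge8n^2$. The left side is then at most $2nw$, and the right side is at least $w^2/(4n)\ge2nw$. Since $|G_{i+1}^{\rm ab}|=2^{r_i}|G_i^{\rm ab}|$, Theorem \ref{thm:step} completes the induction.

Now take $F=1$ and $Y=X^{2/|G|}$ in \eqref{eq:equi}. Each field arises from $|\Aut G|$ surjections, which gives the stated formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The indicator function of finitely many conjugation invariant local conditions is a weight of type $(B,y)$ once $B$ and $y$ are large. So the first claim follows from \eqref{eq:equi}.

For the second, let $E\ne\Q$ be a number field, and choose $j$ primes that do not split completely in $E$. None of them splits completely in a field containing $E$. A prime $p$ splits completely in a $G$-extension with limiting probability $1/(|G|\mu_p(1))$, which is at least some $c_1>0$ independent of $p$. By independence, the fields containing $E$ have upper density at most $(1-c_1)^j$. Let $j\to\infty$.
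\end{proof}

\end{document}
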